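\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fD}{\mathfrak{D}}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}

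\begin{document}

\title{Power growth of ranks of universal lattices over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over every totally real number field $K$, a lattice representing all lattices of rank one has rank at least $\Delta_K^c$, where $c>0$ is an absolute constant. A lattice representing all totally positive integers has rank at least $\Delta_K^c/h_K$. The lattices need not be classical, and the degree $d$ of $K$ is unrestricted. We deduce that the logarithm of the minimal rank of an $n$-universal lattice has order $n^2\log(2n^d\Delta_K)$, uniformly in $K$ and in $n\geq1$. In fixed degree, we show that the minimal rank of a classical $1$-universal lattice is $\Delta_K^{1/2+o(1)}$ whenever the $2$-torsion of the class group has size $\Delta_K^{o(1)}$, which includes all real quadratic fields. The proofs use the recently established quasi-Riemann hypothesis for Hecke $L$-functions.
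\end{abstract}

\maketitle

\section{Introduction}

A positive definite lattice over the ring of integers $\co_K$ of a totally real number field $K$ is \emph{universal} if it represents every totally positive element of $\co_K$. A central question is how the rank of such a lattice must grow with $K$. Kitaoka conjectured that only finitely many fields have a universal classical ternary form, and this was recently proved by Kala, Kominers, Oller and Yatsyna \cite{KKOY}. Their theorem leaves open both non-classical forms and forms of higher rank.

Arbitrarily large ranks were first shown to be necessary by Blomer and Kala \cite{BK}. Quantitative bounds are now known for almost all real quadratic fields \cite{KYZ}, for various families of higher degree \cite{Yat19,KT,Oller}, and for certain cyclic fields of every degree \cite{Yat26}. These results fix the degree or require special structure in the field.

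Park, Visser, Yatsyna and Yoon \cite{PVYY} obtained bounds that hold for all fields. Call a lattice \emph{$n$-universal} if it represents every classical $\co_K$-lattice of rank $n$, and let $U_K(n)$ be the minimal rank of a classical $n$-universal lattice. They studied $\log U_K(n)$ as $n\to\infty$, and showed that for $n\geq3$ only finitely many fields have $U_K(n)$ below a given bound. For $n=2$ their result is conditional. Their method rests on the mass formula and gives nothing for $n=1$, which they pose as an open problem.

\bigskip

Our first theorem treats the case $n=1$, including non-classical lattices. Let $m_1(K)$ be the minimal rank of a $1$-universal lattice, and let $m(K)$ be the minimal rank of a universal lattice, in both cases classical or not. Thus $m(K)\leq m_1(K)\leq U_K(1)$. We write $d$, $\Delta_K$ and $h_K$ for the degree, discriminant and class number of $K$.

\begin{theorem}\label{thm:main}
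There is an effectively computable absolute constant $c>0$ such that, for every totally real number field $K$,
\[
m_1(K)\geq\Delta_K^{c}\qquad\text{and}\qquad m(K)\geq\frac{\Delta_K^{c}}{h_K}.
\]
\end{theorem}

In particular, $m_1(K)$ grows at least exponentially with the degree. The analogue of Kitaoka's conjecture therefore holds in every rank for $1$-universal lattices. It also holds in every rank for universal lattices over fields of bounded class number. In both cases the fields lie in an effectively computable finite set.

The two notions of universality agree when $h_K=1$. In general they differ, because a $1$-universal lattice must also represent the rank one lattices that are not free. Kim \cite{Kim} found infinitely many real quadratic fields with $m(K)\leq8$, so the factor $h_K$ cannot simply be deleted. These fields are cited in \cite{PVYY} as an obstruction for $n=1$, but Theorem~\ref{thm:main} shows that the obstruction concerns only free lattices. The first inequality is nontrivial for all but finitely many fields. The second is expected to be nontrivial for almost all fields, although it is not known that infinitely many fields have such a small class number.

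Combining Theorem~\ref{thm:main} with the mass estimates of \cite{PVYY}, we obtain the order of magnitude of $\log U_K(n)$ in all parameters at once.

\begin{theorem}\label{thm:order}
For every totally real field $K$ of degree $d$ and every $n\geq1$, we have
\[
\log U_K(n)\asymp n^2\log(2n^d\Delta_K),
\]
with absolute implied constants.
\end{theorem}

Hence the first inequality of Theorem~\ref{thm:main} is optimal up to the value of $c$. For classical lattices in fixed degree we can also find the exponent. Let $g_K$ be the index of the squares in the narrow class group, and let $m_{\mathrm{cl}}(K)\leq U_K(1)$ be the minimal rank of a classical universal lattice.

\begin{theorem}\label{thm:exact}
Let $K$ be a totally real field of degree $d$, let $\eps>0$, and put $A=64d^2$. Then
\[
\frac{\Delta_K^{1/2}}{(g_K\log 2\Delta_K)^{A}}\ll_d U_K(1)\ll_{d,\eps}\Delta_K^{1/2+\eps}
\qquad\text{and}\qquad
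m_{\mathrm{cl}}(K)\gg_d\frac{\Delta_K^{1/2}}{(h_K\log 2\Delta_K)^{A}}.
\]
\end{theorem}

By genus theory, this gives $U_K(1)=\Delta_K^{1/2+o(1)}$ for \emph{every} real quadratic field. The same holds whenever $g_K=\Delta_K^{o(1)}$, which is conjectured for all fields of a given degree. For comparison, Kala and Yatsyna \cite{KY} proved $m_{\mathrm{cl}}(K)\ll_d\Delta_K(\log\Delta_K)^{d-1}$.

The proof of Theorem~\ref{thm:main} considers rank one sublattices whose volume is a small prime ideal. As in \cite{BK}, the aim is to force many of them to be orthogonal. There are three steps.
\begin{itemize}
\item The zero-free half-plane of Cureton--Thorner \cite{CT} and Liu \cite{Liu} supplies many small prime ideals. This is the only way in which we use it.
\item When the root discriminant is large, each non-orthogonal pair gives a multiplicative relation between small ideals. Poisson summation shows that there are few such relations.
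\item When the root discriminant is bounded, a height gap confines the sublattices to mutually orthogonal planes. Each plane captures only an exponentially small proportion of the primes, because root discriminants of totally real fields of large degree exceed $4\pi^2$.
\end{itemize}

Section~\ref{sec:prelim} fixes notation, and Sections~\ref{sec:primes}--\ref{sec:bounded} carry out these three steps. Theorems~\ref{thm:main} and~\ref{thm:order} are proved in Section~\ref{sec:uniform}, and Theorem~\ref{thm:exact} in Section~\ref{sec:fixed}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $K$ is totally real of degree $d$. We write $\Delta=\Delta_K$ and $\rho=\Delta^{1/d}$. We denote the different by $\fd$, the absolute norm by $\N$, and the class group and narrow class group by $\Cl$ and $\Cl^+$. We write $\alpha\succ0$ if $\alpha$ is totally positive, and identify $K\otimes\R$ with $\R^d$ using the embeddings $\sigma$ of $K$. Minkowski's bound gives $d\ll\log2\Delta$. Implied constants, and constants denoted by $C$, are absolute unless stated otherwise. The value of $C$ may change from line to line.

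A \emph{lattice} is a finitely generated torsion-free $\co_K$-module $L$ with a totally positive definite quadratic form $Q:L\to\co_K$. We put $b(v,w)=Q(v+w)-Q(v)-Q(w)$, and call $L$ \emph{classical} if $b(L,L)\subseteq2\co_K$.

A \emph{line} is a lattice $\ell=\fb v$ of rank one, where $\fb$ is a fractional ideal. Every line is classical. Its \emph{volume} is the integral ideal $\fb^2Q(v)$. We write $[\fb,\alpha]$ for the line $\fb v$ with $Q(v)=\alpha$, where $0\prec\alpha\in\fb^{-2}$. Let $\cP_L(X)$ be the set of prime ideals of norm at most $X$ that are volumes of lines in $L$.

Suppose that $\ell=\fb v$ and $\ell'=\fb'v'$ are non-orthogonal lines in $L$, with volumes $\fp$ and $\fp'$. Put
\[
\xi=\xi(\ell,\ell')=\frac{b(v,v')^2}{Q(v)Q(v')},\qquad \fc=b(v,v')\,\fb\fb'.
\]
At each embedding we have $\sigma(\xi)=4\cos^2\theta$, where $\theta$ is the angle between $v$ and $v'$. The ideal $\fc$ is integral, and
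\begin{equation}\label{eq:xi}
0\prec\xi\preceq4,\qquad \xi\,\fp\fp'=\fc^2 .
\end{equation}

The following inequality is standard.

\begin{lemma}\label{lem:pairs}
Among $N$ lines in a lattice of rank $r$, at least $N^2/r$ ordered pairs, including the diagonal pairs, are non-orthogonal.
\end{lemma}

\begin{proof}
Use one real embedding, and let $G$ be the Gram matrix of unit vectors on the lines. It has at most $r$ nonzero eigenvalues, so $N^2=(\operatorname{tr}G)^2\leq r\sum_{i,j}G_{ij}^2$. Each $G_{ij}^2$ is at most $1$.
\end{proof}

\begin{lemma}\label{lem:index}
Let $L$ have rank $r$. Suppose that either
\begin{enumerate}
\item[(a)] $L$ is $1$-universal and $H=(\Cl^+)^2$, or
\item[(b)] $L$ is universal and $H$ is trivial.
\end{enumerate}
Then every prime ideal whose narrow class lies in $H$ is the volume of a line in $L$. The index $k=[\Cl^+:H]$ satisfies $k\leq r$ in case \textup{(a)}, and $k\leq rh_K$ in case \textup{(b)}.
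\end{lemma}

\begin{proof}
Such a prime is $\alpha\fb^2$ with $\alpha\succ0$, and with $\fb=\co_K$ in case (b). This proves the first assertion.

Now let $\ell=\fb v\subseteq L$ have volume $\co_K$. Then $\ell=L\cap Kv$. The reflection $x\mapsto x-b(x,v)v/Q(v)$ preserves $L$, since $b(x,v)/Q(v)\in\fb$ for $x\in L$. These reflections generate a finite reflection group of rank at most $r$, in which every reflection is conjugate to one of at most $r$ simple reflections. Conjugate reflections come from isometric lines. Hence $L$ contains at most $r$ isometry classes of lines of volume $\co_K$.

The free lines of volume $\co_K$ correspond to totally positive units modulo squares of units. There are $\#\Cl^+/h_K$ of these, which proves (b).

Let $\Sel\subseteq K^\times/K^{\times2}$ consist of the classes of elements that generate the square of a fractional ideal. The lines of volume $\co_K$ correspond to its totally positive subgroup $\Sel^+$. We have $\#\Sel=2^d\,\#(\Cl/\Cl^2)$ and an exact sequence
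\[
1\to\Sel^+\to\Sel\to\{\pm1\}^d\to\Cl^+/(\Cl^+)^2\to\Cl/\Cl^2\to1.
\]
Thus $\#\Sel^+=g_K$, which proves (a).
\end{proof}

\section{Small prime ideals}\label{sec:primes}

We use the following theorem, which extends the work of OpenAI \cite{OAI} over $\Q(\sqrt{-3})$ to all number fields. Liu obtains a constant slightly below $7/8$. Any absolute constant below $1$ would suffice for our arguments, with different values of $c$ and $A$.

\begin{theorem}[Cureton--Thorner {\cite[Theorem~1.1, Corollary~1.2]{CT}}; Liu {\cite[Main theorem]{Liu}}]\label{thm:qrh}
For every number field and every Hecke character $\chi$ of finite order, $L(s,\chi)$ has no zeros with $\operatorname{Re}s>31/32$.
\end{theorem}

\begin{lemma}\label{lem:pnt}
Let $\chi$ be a primitive finite order Hecke character of $K$ whose conductor has finite part $\ff$. Put $\delta_\chi=1$ if $\chi$ is trivial, and $\delta_\chi=0$ otherwise. For $X\geq2$,
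\[
\sum_{\substack{\N\fp\leq X\\ \N\fp\text{ prime}}}\chi(\fp)\Big(1-\frac{\N\fp}{X}\Big)\log\N\fp=\frac{\delta_\chi X}{2}+O\big(X^{63/64}\log(2\Delta\N\ff)\big).
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:qrh} and \cite[Lemmas 5.4 and 5.6]{LO}, for $63/64\leq\operatorname{Re}s\leq2$ we have
\[
\frac{L'}{L}(s,\chi)+\frac{\delta_\chi}{s-1}\ll\log(2\Delta\N\ff)\log(|s|+2).
\]
Integrate $-\frac{L'}{L}(s,\chi)\frac{X^s}{s(s+1)}$ along $\operatorname{Re}s=2$ and move the contour to $\operatorname{Re}s=63/64$. This gives the formula with all prime powers included. Those whose norm is not prime contribute $O(dX^{1/2}\log X)$.
\end{proof}

Averaging over the characters of $\Cl^+/H$ gives the following.

\begin{cor}\label{cor:primes}
There is an absolute constant $C_1$ with the following property. If $H\subseteq\Cl^+$ is a subgroup of index $k$ and $X\geq(C_1k\log2\Delta)^{64}$, then every coset of $H$ contains at least $X/(4k\log X)$ prime ideals of prime norm at most $X$.
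\end{cor}

\section{Fields of large root discriminant}\label{sec:large}

In this section and the next we bound $\#\cP_L(X)$ from above for an arbitrary lattice $L$. Neither section uses Theorem~\ref{thm:qrh}.

\begin{prop}\label{prop:large}
Let $L$ be a lattice of rank $r$, and let $X=\Delta^{1/4}$. Then
\[
\#\cP_L(X)\leq r^{1/2}X^{3/4}(C_2\log2\rho)^d
\]
for an absolute constant $C_2$.
\end{prop}

\begin{proof}
Put $\cP=\cP_L(X)$ and $N=\#\cP$, so that $N\leq dX$. Put $J=2+\frac12\log_2\rho$, so that $2^{dJ}=4^dX^2$. Choose one line in $L$ for each volume $\fp\in\cP$. Call an ordered pair $(\fp,\fp')$ an \emph{edge} if its lines are non-orthogonal.

Attach $\xi$ and $\fc$ to each edge as in \eqref{eq:xi}, and define integers $j_\sigma\geq0$ by $2^{1-j_\sigma}<\sigma(\xi)\leq2^{2-j_\sigma}$. The \emph{type} of the edge is $(\fc,(j_\sigma)_\sigma)$. Let $T$ be the number of types that occur, and let $S$ be the number of ordered pairs of edges of the same type. By Lemma~\ref{lem:pairs} and the Cauchy--Schwarz inequality,
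\begin{equation}\label{eq:TS}
(N^2/r)^2\leq TS.
\end{equation}

We first bound $T$. From \eqref{eq:xi} we get $\N\xi\geq X^{-2}$, and so $\sum_\sigma j_\sigma\leq dJ$. The number of such tuples is at most
\[
e^d\Big(\sum_{j\geq0}e^{-j/J}\Big)^d\leq e^d(J+1)^d.
\]
Also $\N\fc\leq2^dX=2^{dJ/2}$. The number of such ideals is at most
\[
(2^dX)^{1+1/J}\zeta(1+1/J)^d\leq2^{3d/2}(J+1)^dX.
\]
Hence $T\leq X(CJ)^{2d}$.

To bound $S$, let $\nu(\fa)$ be the number of $\eta\in\fa^{-1}$ with all conjugates in $[-2,2]$. Suppose that the edges $(\fp,\fp')$ and $(\fp_1,\fp_1')$ have the same type, with associated elements $\xi$ and $\xi_1$. Then $\eta=\xi/\xi_1$ satisfies $0\prec\eta\prec2$ and $\eta\fp\fp'=\fp_1\fp_1'$. The first edge and $\eta$ determine the second edge up to order. Therefore
\[
S\leq2\sum_{\fp,\fp'\in\cP}\nu(\fp\fp').
\]

Let $\phi(x)=\big(\sin(\pi x/4)/(\pi x/4)\big)^2$ and $\Phi(x)=\prod_\sigma\phi(x_\sigma)$. Then $\phi>1/3$ on $[-2,2]$, and $\widehat\phi(y)=4\max(0,1-4|y|)$. Poisson summation gives
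\[
\nu(\fa)\leq3^d\sum_{\eta\in\fa^{-1}}\Phi(\eta)=3^d\,\frac{\N\fa}{\Delta^{1/2}}\sum_{\omega\in\fa\fd^{-1}}\widehat\Phi(\omega).
\]
For $\fa=\fp\fp'$ we have $\N\fa\leq\Delta^{1/2}$. If $0\neq\omega\in\fd^{-1}$ and $\widehat\Phi(\omega)\neq0$, then the integral ideal $\omega\fd$ has norm at most $\Delta$. It is thus divisible by $\fp\fp'$ for at most $(\log_2\Delta)^2$ ordered pairs. Consequently
\[
S\leq2\cdot3^d\Big(4^dN^2+(\log_2\Delta)^2\sum_{\omega\in\fd^{-1}}\widehat\Phi(\omega)\Big).
\]
By Poisson summation again, the last sum equals $X^2\sum_{\beta\in\co_K}\Phi(\beta)$. A translate of $[0,1)^d$ contains at most one element of $\co_K$, since the difference of two would have norm less than $1$ in absolute value. Hence
\[
\sum_{\beta\in\co_K}\Phi(\beta)\leq\Big(\sum_{j\in\Z}\max_{[j,j+1]}\phi\Big)^d\leq C^d.
\]
As $N\leq dX$ and $\log_2\Delta\leq2dJ$, we obtain $S\leq X^2(CJ)^{2d}$. Now \eqref{eq:TS} gives $N^4\leq r^2X^3(CJ)^{4d}$.
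\end{proof}

\section{Fields of bounded root discriminant}\label{sec:bounded}

When $\rho$ is bounded, the factor $(C_2\log2\rho)^d$ can exceed the saving in Proposition~\ref{prop:large}. For these fields we use much smaller primes and a different argument.

\begin{prop}\label{prop:bounded}
For every $\rho_0$ there are $c_0>0$ and $d_0$ with the following property. If $\rho\leq\rho_0$, $d\geq d_0$ and $X=e^{d/50}$, then every lattice $L$ of rank $r$ satisfies
\[
\#\cP_L(X)\leq rXe^{-c_0d}.
\]
\end{prop}

We keep the notation $X=e^{d/50}$ throughout this section.

\subsection{A height gap for three lines}
The next lemma is in the spirit of Breuillard's height gap theorem \cite{Breuillard}, applied to three reflections. We give a direct proof.

\begin{lemma}\label{lem:plane}
Let $\ell_0,\ell_1,\ell_2$ be lines in a lattice whose volumes $\fp_0,\fp_1,\fp_2$ are distinct primes of norm at most $X$, none dividing $210$. If $\ell_0$ is orthogonal to neither $\ell_1$ nor $\ell_2$, then the three lines lie in a plane.
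\end{lemma}

\begin{proof}
For $i=1,2$, put $\xi_i=\xi(\ell_0,\ell_i)$ and $u_i=4-\xi_i$. We first bound $\N u_i$.

Let $P_m$ be the monic integer polynomial of degree $m-1$ with $P_m(4\cos^2\theta)=\sin^2m\theta/\sin^2\theta$. Put $P=\prod_{m=1}^8P_m^{9-m}$, which has degree $84$. Apply Hadamard's inequality to the Vandermonde determinant of $1,z,\dots,z^8$, where $z=e^{2\sqrt{-1}\,\theta}$. This gives $\prod_{m=1}^8(4\sin^2m\theta)^{9-m}\leq9^9$, and hence
\begin{equation}\label{eq:vandermonde}
0\preceq u_i^{36}P(\xi_i)\preceq3^{18}.
\end{equation}
The nonzero roots of $P$ have the form $|1+\zeta|^2$, where $\zeta$ is a root of unity of order at most $8$. They are therefore units away from $210$. By \eqref{eq:xi}, $\xi_i$ has odd valuation at $\fp_0$, so $P(\xi_i)\neq0$. The ideal $P(\xi_i)(\fp_0\fp_i)^{84}$ is integral, so $\N P(\xi_i)\geq X^{-168}$. Taking norms in \eqref{eq:vandermonde} yields
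\[
\N u_i\leq3^{d/2}X^{14/3}.
\]

Write $\ell_i=\fb_iv_i$, $Q_i=Q(v_i)$ and $b_{ij}=b(v_i,v_j)$, and put
\[
D=\frac{\det(b_{ij})}{2Q_0Q_1Q_2}
=\frac{4Q_0Q_1Q_2+b_{01}b_{02}b_{12}-Q_0b_{12}^2-Q_1b_{02}^2-Q_2b_{01}^2}{Q_0Q_1Q_2}.
\]
Every term of the last numerator lies in $(\fb_0\fb_1\fb_2)^{-2}$, so $D\fp_0\fp_1\fp_2$ is integral. At each embedding, $D/4$ is the Gram determinant of three unit vectors. Projecting the last two orthogonally to the first shows that $0\preceq D\preceq u_1u_2/4$. If $D\neq0$, then
\[
X^{-3}\leq\N D\leq(3/4)^dX^{28/3}.
\]
This implies $\log(4/3)\leq37/150$, which is false. Hence $D=0$.
\end{proof}

\subsection{The residue of the zeta function}
Let $\kappa_K$ be the residue of $\zeta_K$ at $s=1$. The following estimate belongs to the circle of ideas in \cite{Odlyzko,TV}. We include the proof because the constant matters.

\begin{lemma}\label{lem:residue}
If $\rho\leq\rho_0$ and $d$ is sufficiently large in terms of $\rho_0$, then $(2\pi)^d\kappa_K\Delta^{-1/2}\leq e^{-d/5}$.
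\end{lemma}

\begin{proof}
Let $0<y\leq1$ and $f(x)=e^{-y|x|}$, and let $\gamma$ be Euler's constant. Since $\widehat f\geq0$, the unconditional discriminant inequality obtained from the explicit formula \cite{Poitou} applies. It reads
\begin{align*}
\frac{\log\Delta}{d}\geq{}&\gamma+1+\log4\pi-\int_0^\infty(1-f(x))\Big(\frac1{\sinh x}+\frac1{2\cosh^2(x/2)}\Big)dx\\
&-\frac4d\int_0^\infty f(x)\,dx+\frac4d\sum_{\fp}\sum_{m\geq1}\frac{\log\N\fp}{1+\N\fp^m}f(m\log\N\fp).
\end{align*}
The first integral is $O(y)$ and the second is $1/y$. For every integer $q\geq2$ we have
\[
\sum_{m\geq1}q^{-my}\Big(\frac{2\log q}{1+q^m}-\frac1{mq^m}\Big)\geq0.
\]
Indeed, the only negative bracket occurs for $(q,m)=(2,1)$ and exceeds $-0.04$, while the bracket for $(2,2)$ exceeds $0.15$. Therefore
\[
\log\zeta_K(1+y)\leq\tfrac12\log\Delta-\tfrac d2(\gamma+1+\log4\pi)+O(dy)+2/y.
\]

By the Hadamard product, $s(s-1)\Delta^{s/2}(\pi^{-s/2}\Gamma(s/2))^d\zeta_K(s)$ is increasing for $s\geq1$. Comparing $s=1$ with $s=1+y$ gives $\kappa_K\leq2\Delta^{y/2}\zeta_K(1+y)$. Thus
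\[
\frac1d\log\frac{(2\pi)^d\kappa_K}{\Delta^{1/2}}\leq-\frac{\gamma+1-\log\pi}{2}+O_{\rho_0}(y)+O\Big(\frac1{dy}\Big).
\]
Since $(\gamma+1-\log\pi)/2=0.216\ldots$, it suffices to take $y$ small and then $d$ large.
\end{proof}

\subsection{Binary lattices}

\begin{lemma}\label{lem:binary}
Proposition~\ref{prop:bounded} holds for lattices of rank two.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\rho_0$. Let $M$ be a binary lattice and put $N=\#\cP_M(X)$. We may assume that $N\geq2$. Choose lines $\ell_0,\ell_1\subseteq M$ with distinct volumes $\fp_0,\fp_1\in\cP_M(X)$. They span $KM$, because the volumes of proportional lines differ by a square. Identify $KM$ with a totally imaginary quadratic extension $E$ of $K$, so that $Q=a\N_{E/K}$ for some $a\succ0$. Put $\fA=\co_EM$.

Localise at a prime $\fq$ of $K$. One of $\ell_0,\ell_1$ then has a generator $x$ such that $Q(x)$ is a unit. For $y\in M$, the element $y/x$ has relative norm $Q(y)/Q(x)$ and relative trace $b(x,y)/Q(x)$, so it is integral at $\fq$. Thus $x$ generates $\fA$ locally, and it follows that
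\[
a\N_{E/K}\fA=\co_K.
\]
Now take $y$ to be a local generator of the other line. The discriminant of $y/x$ generates $(4-\xi)\fp_0\fp_1$ locally, where $\xi=\xi(\ell_0,\ell_1)$, read as $0$ if the lines are orthogonal. So the relative discriminant of $E/K$ divides this ideal, and
\[
\Delta^2\leq|\Delta_E|\leq4^dX^2\Delta^2\leq C^d.
\]

Let $G$ be the quotient of the class group of $E$ by the image of $\Cl$. Then $\#G\geq h_E/h_K$, and the regulators satisfy $R_E\leq2^{d-1}R_K$. The class number formulas for $E$ and $K$, together with Lemma~\ref{lem:residue}, give
\begin{equation}\label{eq:density}
\frac{\kappa_E}{\#G}\leq\frac{(2\pi)^d\,2^{d-1}h_KR_K}{|\Delta_E|^{1/2}}\leq\frac{(2\pi)^d\kappa_K}{\Delta^{1/2}}\leq e^{-d/5}.
\end{equation}

If $\fb v\subseteq M$ has prime volume $\fp$, then $\fb v\fA^{-1}$ is an integral ideal of $E$ with relative norm $\fp$. Its class in $G$ is that of $\fA^{-1}$. We thus have $N$ distinct prime ideals of $E$, of norm at most $X$, in a single class of $G$. For any $j\geq1$, their $j$-fold products give at least $N^j/j!$ ideals of norm at most $Y=X^j$ in a single class $\mathcal C\in G$.

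We count the integral ideals in $\mathcal C$ with the weight
\[
W(x)=\frac1{2\pi i}\int_{(2)}x^{-s}e^{s^2d/10}\,\frac{ds}{s}.
\]
This is the probability that a centred normal variable of variance $d/5$ exceeds $\log x$. So $W\geq0$, and $W(x)\geq1/2$ for $x\leq1$. For every character $\chi$ of $G$, the convexity bound \cite{Rademacher} gives $|L(s,\chi)|\leq(C(1+|s|))^{Cd}$ when $1/2\leq\operatorname{Re}s\leq2$ and $|s-1|\geq1/2$. Moreover,
\[
\int_\R(1+|t|)^{Cd}e^{-t^2d/10}\,dt\leq e^{O(d)}.
\]
Detecting $\mathcal C$ by characters and moving the contour to $\operatorname{Re}s=1/2$, we obtain
\[
\frac{N^j}{2\,j!}\leq\sum_{\mathfrak B\in\mathcal C}W\Big(\frac{\N\mathfrak B}{Y}\Big)\leq e^{d/10}\frac{\kappa_E}{\#G}\,Y+C^dY^{1/2}.
\]
Choose $j=j(\rho_0)$ so that $Ce^{-j/100}\leq e^{-1/10}$. By \eqref{eq:density}, the right side is then at most $2e^{-d/10}Y$. Hence $N\leq4jXe^{-d/(10j)}$, which proves the lemma.
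\end{proof}

\subsection{Proof of Proposition~\ref{prop:bounded}}
Discard the at most $4d$ primes dividing $210$, and choose one line in $L$ for each remaining volume in $\cP_L(X)$. No two of these lines are proportional. Join two distinct lines if they are non-orthogonal.

Different components of this graph are orthogonal, so there are at most $r$ components. By Lemma~\ref{lem:plane}, two edges with a common vertex span the same plane. Hence every component with more than one vertex lies in a binary sublattice of $L$. By Lemma~\ref{lem:binary}, there is $c_0'=c_0'(\rho_0)>0$ such that, for large $d$,
\[
\#\cP_L(X)\leq4d+r\max\big(1,\,2Xe^{-c_0'd}\big).
\]
The proposition follows with $c_0=\min(c_0'/2,1/100)$, after increasing $d_0$. \qed

\section{Bounds uniform in the field}\label{sec:uniform}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $L$, $r$, $H$ and $k$ be as in either case of Lemma~\ref{lem:index}. By Corollary~\ref{cor:primes}, for every $X\geq2$ we have
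\begin{equation}\label{eq:dichotomy}
k>\frac{X^{1/64}}{C_1\log2\Delta}\qquad\text{or}\qquad\#\cP_L(X)\geq\frac{X}{4k\log X}.
\end{equation}
We claim that $rk\gg\Delta^{c_1}$ for an absolute constant $c_1>0$. Fix $\rho_0\geq16$ such that $C_2\log2\rho\leq\rho^{1/32}$ whenever $\rho>\rho_0$.

If $\rho>\rho_0$, take $X=\Delta^{1/4}$. The first alternative in \eqref{eq:dichotomy} gives the claim directly. Under the second, Proposition~\ref{prop:large} gives
\begin{equation}\label{eq:eighth}
kr^{1/2}\geq\frac{\Delta^{1/16}}{(C_2\log2\rho)^d\log\Delta}\geq\frac{\Delta^{1/32}}{\log\Delta}.
\end{equation}

If $\rho\leq\rho_0$ and $d\geq\max(d_0,50)$, take $X=e^{d/50}$. By \eqref{eq:dichotomy} and Proposition~\ref{prop:bounded}, either $k\gg e^{d/3200}/d$ or $rk\geq e^{c_0d}/d$. Since $\Delta\leq\rho_0^d$, the claim follows again. In the remaining case $\Delta$ is bounded, and the claim is trivial.

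Lemma~\ref{lem:index} now gives $m_1(K)^2\gg\Delta^{c_1}$ and $(h_Km(K))^2\gg\Delta^{c_1}$. A line represents only one square class, so $m_1(K)\geq m(K)\geq2$. The implied constants can therefore be removed by decreasing the exponent. Every constant in the argument is effective. \qed

\medskip

\textbf{Remark.} By \eqref{eq:eighth}, if $\rho\to\infty$ and $g_K=\Delta^{o(1)}$, then $m_1(K)\geq\Delta^{1/8-o(1)}$, however the degree varies. If $\rho\to\infty$ and $h_K=\Delta^{o(1)}$, the same bound holds for $m(K)$.

\subsection{Proof of Theorem~\ref{thm:order}}
Put $\cL_n=\log(2n^d\Delta)$. Let $b_n$ be the number of isometry classes of classical unimodular lattices of rank $n$, and let $a_n$ be the number of those that are orthogonally indecomposable. We use three facts from \cite{PVYY}, where $I_n$ denotes the sum of $n$ squares.
\begin{enumerate}
\item[(i)] Every classical lattice of rank $n$ is represented by a unimodular lattice on $I_{n+3}\otimes K$. These form at most $5^{d/2}$ genera, each of mass at most $\exp(Cn^2\cL_n)$ (Lemma~3.7, Proposition~3.10 and Theorem~5.9).
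\item[(ii)] For $n$ larger than an absolute constant, $\log b_n\geq n^2\cL_n/8$ (the lower bound for the mass of $I_n$ in Theorem~5.3, with Stirling's formula).
\item[(iii)] We have $a_n\leq U_K(n)$ (Lemma~4.1).
\end{enumerate}

The automorphism group of a lattice $M$ of rank $n+3$ acts faithfully on $M/3M$, so it has order at most $3^{d(n+3)^2}$. Taking the orthogonal sum of all the classes in (i) gives $\log U_K(n)\leq C_3n^2\cL_n$ for an absolute constant $C_3$.

For bounded $n$, the lower bound follows from $U_K(n)\geq U_K(1)\geq\max(2,\Delta^c)$. Suppose that $n$ is large, and put $Z=(C_3\cL_n\log U_K(n))^{1/2}$. For $j\leq n$ we have
\[
\log U_K(j)\leq\min\big(\log U_K(n),\,C_3j^2\cL_n\big)\leq jZ,
\]
so $a_j\leq e^{jZ}$ by (iii). Splitting a unimodular lattice into indecomposable components gives $b_n\leq2^ne^{nZ}$. By (ii), $Z\gg n\cL_n$, which is the required bound. \qed

\section{The exponent in fixed degree}\label{sec:fixed}

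In this section, implied constants may depend on $d$, and on $\eps$ where it appears.

\subsection{The upper bound in Theorem~\ref{thm:exact}}
We first reduce to finitely many lines. This combines the norm bound for indecomposables from \cite{KY} with a parity argument of Eisenbrand and Shmonin \cite{ES}.

\begin{lemma}\label{lem:reduce}
Suppose that $L$ represents every line whose volume is squarefree of norm at most $\Delta$. Then the orthogonal sum of $2^{d+2}$ copies of $L$ is $1$-universal.
\end{lemma}

\begin{proof}
Every line lies in a line whose volume is a squarefree divisor of its own. So $L$ represents all lines whose volume has norm at most $\Delta$.

Given a line $[\fb,\alpha]$, write $\alpha=\beta_1+\dots+\beta_s$ with $0\prec\beta_i\in\fb^{-2}$. Choose this decomposition with $s$ maximal and, subject to that, with $\sum\Tr\beta_i^2$ minimal. If $\N(\beta_i\fb^2)>\Delta$, then Minkowski's theorem gives a nonzero $x\in\fb^{-1}$ with $x^2\prec\beta_i$, contradicting the maximality of $s$. Hence $L$ represents each $[\fb,\beta_i]$.

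If two distinct $\beta_i$ were congruent modulo $2\fb^{-2}$, replacing both by their mean would decrease $\sum\Tr\beta_i^2$. So the $\beta_i$ take at most $2^d$ values. Writing the multiplicity of each value as a sum of four squares gives the required representation of $[\fb,\alpha]$.
\end{proof}

Let $[\fb,\alpha]$ have squarefree volume $\fa$ with $\N\fa\leq\Delta$. We embed it in a binary lattice of small determinant. Let $\Sigma$ be the set of odd primes dividing $\N\fa$. By Lemma~\ref{lem:pnt} over $\Q$,
\[
\sum_{\substack{q\leq Y\\ q\text{ prime}}}\Big(1-\frac qY\Big)\log q\prod_{p\in\Sigma}\Big(1+\Big(\frac{-q}{p}\Big)\Big)=\frac Y2+O\big(2^{\#\Sigma}Y^{63/64}\log2\Delta\big).
\]
By the divisor bound, this is positive for some $Y\ll\Delta^\eps$ that is independent of $\fa$. Hence there is a prime $q\leq Y$ such that $-q$ is a square, possibly zero, modulo every prime dividing $\N\fa$. As $\fa$ is squarefree, there is $t\in\Z$ with $t^2+q\in\fa$.

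Put $E=K(\sqrt{-q})$ and
\[
M=\fb+\fb\fa^{-1}(t+\sqrt{-q}),\qquad Q=\alpha\N_{E/K}.
\]
Since $\alpha\fb^2=\fa$ and $t^2+q\in\fa$, this is a classical lattice containing $[\fb,\alpha]$. It is stable under $\sqrt{-q}$, and the bilinear form $b/2$ has determinant ideal $q\co_K$.

We count the isometry classes of $M$ that can occur for a fixed $q$. Put $\fA=\co_EM$ and $\fn=\alpha\N_{E/K}\fA$. Then $4q\fA\subseteq M\subseteq\fA$, and so $(4q)^2\fn\subseteq\co_K$. Also $\fn\supseteq Q(M)$, and the value of the determinant gives $4q\in\fn^2$. This leaves $O(1)$ possibilities for $\fn$.

Given $\fn$, the class of $\fA$ lies in one fibre of the norm map from the class group of $E$ to $\Cl$. This map is onto, since $E/K$ ramifies at infinity, so there are $h_E/h_K$ choices. Replacing $(M,\alpha)$ by the isometric lattice $(zM,\alpha/\N_{E/K}z)$, we may fix $\fA$ in its class. Then $\alpha$ has at most $2^d$ possible values modulo squares of units, and there are $q^{O(1)}$ modules between $4q\fA$ and $\fA$. Finally, the class number formula and the convexity bound give
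\[
h_E/h_K\ll(|\Delta_E|/\Delta)^{1/2}L(1,\chi_{E/K})\ll q^{O(1)}\Delta^{1/2+\eps}.
\]

The orthogonal sum of all these $M$, over all $q\leq Y$, satisfies the hypothesis of Lemma~\ref{lem:reduce}. Hence $U_K(1)\ll Y^{O(1)}\Delta^{1/2+\eps}$. Since $\eps$ is arbitrary, this proves the upper bound. \qed

\subsection{The lower bounds in Theorem~\ref{thm:exact}}
We adapt the method of elements of trace one \cite{Yat19,KT,Oller,Yat26}. A small prime ideal replaces the usual assumption on the codifferent, and a relative trace takes care of subfields.

For a subfield $F\subseteq K$, put $B_F=d^2\Delta_F+\mu_F$, where $\mu_F$ is the covering radius of $\co_F$ in the supremum norm. Start with $F=\Q$. While some $\theta\in\co_K\setminus F$ has all its conjugates in $[-B_F,B_F]$, replace $F$ by $F(\theta)$. This stops after at most $d$ steps, at a field $F$ belonging to a finite set that depends only on $d$. We may assume that $e=[K:F]\geq2$, since otherwise $\Delta\ll1$. Let $\fD$ be the different of $K/F$.

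Let $L$ be a classical lattice as in Lemma~\ref{lem:index}, so that $k=g_K$ in case (a) and $k\leq2^dh_K$ in case (b). By Corollary~\ref{cor:primes}, there is a prime ideal $\fp$ of prime norm $p\leq(C_1k\log2\Delta)^{64}$ such that
\[
\Lambda:=\fp\fD^{-1}=\delta\fb^2\qquad\text{with }\delta\succ0,
\]
where $\fb=\co_K$ in case (b).

Suppose that some $\theta\in\fp^{-1}\setminus F$ has all its conjugates in $[-B_F,B_F]$. By the choice of $F$ it is not integral, so its denominator ideal is $\fp$. This ideal is extended from $\Q(\theta)$ and has prime norm, so $K=\Q(\theta)$. The discriminant of $p\theta$ then shows that $\Delta\ll p^{d^2}$, and the desired bounds are trivial. We may thus assume that no such $\theta$ exists.

Let $V$ be the kernel of $\Tr_{K/F}$ on $K\otimes\R$, which is the orthogonal complement of $F\otimes\R$. Put $\Gamma=\Lambda\cap V$. We have $\Tr_{K/F}\Lambda=\co_F$. Indeed, if this trace were contained in a prime $\fq$ of $F$, then $\fq\co_K$ would divide $\fp$, which is impossible as $e\geq2$. Hence
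\[
\operatorname{covol}\Gamma\asymp\operatorname{covol}\Lambda=p\,\Delta_F^{e}\Delta^{-1/2}\asymp p\Delta^{-1/2}.
\]

The dual of $\Gamma$ is the projection to $V$ of $\Lambda^{-1}\fd^{-1}\subseteq\Delta_F^{-1}\fp^{-1}$. Suppose that $\omega\in\Lambda^{-1}\fd^{-1}$ had a nonzero projection of length at most $d^2$. Subtracting a suitable element of $\co_F$ from $\Delta_F\omega$ would then give an element $\theta$ of the kind just excluded. So all nonzero dual vectors are longer than $d^2$. By the transference theorem \cite{Banaszczyk}, the covering radius of $\Gamma$ times the dual minimum is at most $(\dim V)/2$. The covering radius is therefore less than $1/(2d)$.

The elements $\beta\in\Lambda$ with $\Tr_{K/F}\beta=1$ form a coset of $\Gamma$ in the affine space $1/e+V$. Those at distance less than $1/d$ from $1/e$ are totally positive, and their Voronoi cells cover the ball of radius $1/(2d)$ about $1/e$. Hence
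\[
\#\{\beta\in\Lambda:\ \beta\succ0,\ \Tr_{K/F}\beta=1\}\gg\Delta^{1/2}/p.
\]

For each such $\beta$, the lattice $L$ represents $[\fb^{-1},\beta/\delta]$. So there is $v_\beta\in\fb L$ with $Q(v_\beta)=\beta/\delta$. Since $L$ is classical,
\[
\langle x,y\rangle=\Tr_{K/F}\big(\delta\,b(x,y)/2\big)
\]
is a totally positive definite $\co_F$-valued bilinear form on $\fb L$, and $\langle v_\beta,v_\beta\rangle=1$. If $\beta\neq\beta'$, then $v_\beta\neq\pm v_{\beta'}$. All conjugates of the integer $\langle v_\beta,v_{\beta'}\rangle$ then lie in $(-1,1)$, so it vanishes. The $v_\beta$ are thus linearly independent over $F$, and $re\gg\Delta^{1/2}/p$. This proves both lower bounds. \qed

\section{Further problems}

Our results leave the following questions open.
\begin{itemize}
\item Does $m(K)$ grow exponentially with the degree, whatever the class number? Our method needs many principal ideals of small norm, and we cannot guarantee these when $h_K$ is large.
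\item Is $m_1(K)=\Delta_K^{1/2+o(1)}$ in fixed degree, or can non-classical $1$-universal lattices be much smaller than classical ones?
\item Can the factor $g_K$ be removed from Theorem~\ref{thm:exact} without bounding the $2$-torsion of the class group?
\item For fixed $d$ and $n\geq2$, does $\log U_K(n)/\log\Delta_K$ converge, and to what limit?
\end{itemize}

\end{document}
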